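\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}\setlist[enumerate]{nosep,label=\textnormal{(\arabic*)}}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\FP}{\mathrm{FP}}
\newcommand{\bt}[1]{b^{(2)}_{#1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\inv}{^{-1}}
\newcommand{\germ}{{\textstyle\prod^*}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\h}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rk}{rk}
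\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\low}{low}
\DeclareMathOperator{\wt}{wt}

\title[The top-dimensional $L^2$-Betti number]{On the top-dimensional $L^2$-Betti number of locally indicable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a group of finite type whose top-dimensional $L^2$-Betti number vanishes. We prove that the rational cohomological dimension drops along every normal residual chain of $G$ with locally indicable quotients, answering a question of Fisher and S\'anchez-Peralta. We also prove that every group of geometric dimension two with vanishing second $L^2$-Betti number is coherent.
\end{abstract}

\maketitle

\section{Introduction}

A normal subgroup of small dimension can force $L^2$-Betti numbers to vanish: if $G/N$ is infinite and amenable, then $\bt{i}(G)=0$ for $i>\cd_\Q(N)$, by a theorem of Gaboriau \cite[Th\'eor\`eme 6.6]{Gab}.

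A converse needs a supply of quotients, and converses have been proved under progressively weaker residual hypotheses. Suppose that $G$ is of type $\FP(\Q)$, that $\cd_\Q(G)=n$, and that $\bt{n}(G)=0$. If $G$ is RFRS, then Fisher \cite{Fis}, extending work of Kielak and Linton \cite{KL}, showed that $G$ virtually maps to $\Z$ with a kernel of smaller dimension. Fisher and Klinge \cite{FK} obtained a dimension drop for residually \{poly-$\Z$ virtually nilpotent\} groups, and Fisher and S\'anchez-Peralta \cite[Theorem 1.1]{FSP} did so for all residually poly-$\Z$ groups. The latter authors asked whether, in dimension two, any product closed class of locally indicable groups would do \cite[Question 1.3]{FSP}, as Linton had shown for one-relator groups \cite[Corollary 3.3]{Lin}. We prove that this is so in every dimension.

\begin{thm}\label{thm:intro_main}
Let $G$ be a group of type $\FP_{n-1}(\Q)$ with $\cd_\Q(G)=n\geqslant 1$. Let $G=N_0\geqslant N_1\geqslant\cdots$ be normal subgroups with trivial intersection such that every $G/N_i$ is locally indicable. Consider the statements:
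\begin{enumerate}
\item $\bt{n}(G)=0$;
\item $\cd_\Q(N_i)<n$ for all sufficiently large $i$.
\end{enumerate}
Then \textnormal{(1)} implies \textnormal{(2)}. If the groups $G/N_i$ are amenable, then \textnormal{(1)} and \textnormal{(2)} are equivalent.
\end{thm}

Amenability cannot be dropped from the last sentence, as the trivial subgroup of a non-Abelian free group shows. Theorem~\ref{thm:intro_main} is a case of Theorem~\ref{thm:main}, which allows other fields and only asks the subgroups to avoid a fixed finite set. In dimension two we obtain the answer to the question above.

\begin{cor}\label{cor:free_by_C}
Let $\mathcal C$ be a non-empty class of locally indicable groups closed under finite direct products, and let $G$ be a finitely generated residually $\mathcal C$ group with $\cd_\Q(G)\leqslant 2$ and $\bt{2}(G)=0$. Then $G$ has a homomorphism with free kernel to a group in $\mathcal C$. In particular, $G$ is free-by-$\mathcal C$ if $\mathcal C$ is also closed under subgroups.
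\end{cor}

The main application of dimension drop theorems has been to \emph{coherence}, the property that all finitely generated subgroups are finitely presented; see \cite[Corollary C]{FK} and \cite[Corollary 4.6]{FSP}. Our method applies to groups that converge to $G$ from above as well as to quotients of $G$, and this removes the residual hypothesis altogether.

\begin{thm}\label{thm:intro_coherence}
Let $G$ be a group of geometric dimension at most two with $\bt{2}(G)=0$. Then $G$ is locally indicable and coherent.
\end{thm}

The coherence of these groups is predicted by conjectures of Gromov and Wise \cite{Wis}; it is the implication (2) $\Rightarrow$ (1) of \cite[Conjecture 1.1]{FLS}. Jaikin-Zapirain and Linton proved that locally indicable groups of cohomological dimension two with $\bt{2}=0$ are homologically coherent, and deduced coherence in the presence of a suitable hierarchy, notably for one-relator groups \cite[Theorems 1.1--1.3]{JL}. We need no hierarchy.

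The proofs in \cite{FK,FSP} use the description of the Hughes-free division ring along a series with Abelian factors, following Okun and Schreve \cite{OS}. A locally indicable quotient need not have such a series of finite length. We induct instead on the complexity of rational expressions, a technique of Hughes \cite{Hug}, Dubrovin \cite{Dub}, and Dicks, Herbera, and S\'anchez \cite{DHS} that is also central to \cite{Gra,JLA}. The induction shows that a given element of the division ring acts on Malcev--Neumann series over $G/N$ with coefficients in $k[N]$ once $N$ is deep enough. The argument of \cite{FSP} next writes every subset of a poly-$\Z$ group as a finite union of sets that are each well-ordered in some order. We avoid this step: one order and its reverse already split the top boundary map over $k[N]$, as happens for maps to $\Z$ in \cite{Fis}.

If the geometric dimension is replaced by $\cd_\Q$, then our conclusion is weaker than coherence: each finitely generated subgroup of a locally indicable group with $\cd_\Q\leqslant 2$ and $\bt{2}=0$ is the largest locally indicable quotient of a finitely presented group (Theorem~\ref{thm:li_fp}). We do not settle the following.

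\begin{q}
Is every locally indicable group $G$ with $\cd_\Q(G)\leqslant 2$ and $\bt{2}(G)=0$ coherent?
\end{q}

\section{Preliminaries}

We fix a field $k$. For a ring $R$, we regard $R^a$ as a right module of columns, on which matrices act from the left. An \emph{$R$-ring} is a ring with a homomorphism from $R$. ``Almost all'' means all but finitely many.

A group is \emph{locally indicable} if every non-trivial finitely generated subgroup maps onto $\Z$. Equivalently, it has a \emph{Conradian} left-invariant order; see \cite[Section 2]{Gra}. In such an order, if $C$ is the smallest convex subgroup containing a given non-trivial finitely generated subgroup, then there is an order-preserving homomorphism $\theta\colon C\to\R$ whose kernel is the largest proper convex subgroup of $C$. Reverses and lexicographic extensions of Conradian orders are Conradian. For a left-ordered group $G$, we write $k((G))$ for the left $k[G]$-module of formal series $\sum\lambda_g g$ with well-ordered support.

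Let $G$ be locally indicable and let $\D$ be a division ring containing $k[G]$ and generated by it. For $H\leqslant G$, let $\D_H$ be the division subring generated by $k[H]$. The ring $\D$ is \emph{Hughes-free} if the powers of $t$ are linearly independent over $\D_K$ whenever $K\rtimes\langle t\rangle$ is a finitely generated subgroup of $G$. (In this notation $t$ always has infinite order.) Such a ring is unique if it exists \cite{Hug}, and is denoted by $\D_{k[G]}$ or $\D_G$. It exists if $k$ has characteristic zero \cite{JLA}, and for every $k$ if $G$ is residually \{locally indicable and amenable\} \cite[Corollary 1.3]{Jai}. We put $b_n^{\D_{k[G]}}(G)=\dim_{\D_G}\h_n(G;\D_G)$.

\begin{thm}[{Gr\"ater \cite[Theorem 8.1 and Corollary 8.3]{Gra}; see also \cite[Section 2]{JL}}]\label{thm:grater}
Suppose that $\D_{k[G]}$ exists. For every Conradian order on $G$, the left $k[G]$-module structure of $k((G))$ extends to a $\D_G$-module structure. For every $H\leqslant G$, representatives of distinct cosets of $H$ are linearly independent over $\D_H$.
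\end{thm}

Thus, if $K\trianglelefteq H\leqslant G$, then $\D_K$ and $H$ generate a crossed product $\D_K*H/K$. If $H/K$ is amenable, then this domain is Ore by Tamari's theorem (see the appendix to \cite{Bar}), and its ring of fractions is $\D_H$. In particular, if $H=K\rtimes\langle t\rangle$, then $\D_H$ embeds in the skew Laurent series ring $\D_K((t))$.

The next observation is used in the same way in \cite{JL}.

\begin{lem}\label{lem:fg}
Let $R$ be a subring of a division ring $\D$. A projective $R$-module $P$ with $\dim_\D(P\otimes_R\D)<\infty$ is finitely generated.
\end{lem}
\begin{proof}
Write $P$ as a summand of a free module $F$. Then $P\otimes\D\subseteq F_0\otimes\D$ for a submodule $F_0$ spanned by finitely many basis elements. Hence $P\subseteq F_0$, and the retraction $F\to P$ maps $F_0$ onto $P$.
\end{proof}

A \emph{Sylvester rank function} on $R$ is a function $\rho$ from matrices over $R$ to $\R_{\geqslant0}$ such that $\rho(0)=0$, $\rho(1)=1$, $\rho(BC)\leqslant\min\{\rho(B),\rho(C)\}$, and
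\[
\rho\begin{pmatrix}B&X\\0&C\end{pmatrix}\geqslant\rho(B)+\rho(C),\quad\text{with equality if }X=0.
\]
By Malcolmson's theorem \cite{Mal}, an integer-valued Sylvester rank function is the rank over a division $R$-ring generated by the image of $R$, and this $R$-ring is unique up to isomorphism.

For any group $\Gamma$, the algebra of affiliated operators $\U(\Gamma)$ is the Ore localisation of the von Neumann algebra $\mathcal N(\Gamma)$; see \cite[Chapters 6 and 8]{Luc}. It has a Sylvester rank function $\rk_\Gamma$. Only zero matrices have rank zero, and square matrices of full rank are invertible. The rank of an idempotent matrix over $\Q[\Gamma]$ is its \emph{trace}, the sum of the coefficients of $1$ in its diagonal entries. If $\Gamma$ is locally indicable, then $\D_{\Q[\Gamma]}$ is the division closure of $\Q[\Gamma]$ in $\U(\Gamma)$ \cite{JLA}, so that $b_n^{\D_{\Q[\Gamma]}}(\Gamma)=\bt{n}(\Gamma)$.

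For a sequence of rings $R_i$, we write $\germ R_i=\prod_i R_i/\bigoplus_i R_i$, and $(x^{(i)})$ for a sequence representing an element $x$ of this ring. If $G$ is the direct limit of a sequence of epimorphisms $\Gamma_0\to\Gamma_1\to\cdots$, then lifting elements to $\Gamma_0$ gives a well-defined homomorphism $k[G]\to\germ k[\Gamma_i]$.

\section{The complexity of rational expressions}

In this section $G$ is locally indicable and $\D_{k[G]}$ exists. We set up a version of the complexity of \cite{DHS}. It is defined on formal expressions, so that it can be used in rings other than $\D_G$.

We define rings $k[G]=\X_0\subseteq\X_1\subseteq\cdots$ with compatible homomorphisms $x\mapsto\bar x$ to $\D_G$. Each $\X_n$ is the skew group ring of $G$ over the free $k$-algebra on a $G$-set of symbols $[y]$, called \emph{atoms}. It therefore has a $k$-basis of \emph{monomials} $[y_1]\cdots[y_l]g$ with $l\geqslant0$ and $g\in G$. An element is \emph{normalised} if one of its monomials has $g=1$. The atoms of $\X_{n+1}$ are the symbols $[y]$ with $y\in\X_n$ normalised and $\bar y\neq0$, and we set
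\[
g[y]g\inv=[gyg\inv],\qquad \overline{[y]}=\bar y\inv .
\]
The elements of $\X=\bigcup\X_n$ are called \emph{expressions}. Every non-zero expression is a normalised one multiplied on the right by an element of $G$.

The \emph{source} $S(x)$ is defined recursively as the subgroup generated by the elements $g$ and the subgroups $S(y_j)$, as $[y_1]\cdots[y_l]g$ runs over the monomials of $x$. It is finitely generated. For $H\leqslant G$, the expressions with source in $H$ form a subring $\X_H$. Its image in $\D_G$ is closed under inverting non-zero elements, and so equals $\D_H$.

Let $\oplus$ be the natural sum of ordinals. It is strictly increasing in each argument, and a finite natural sum of ordinals less than $\omega^\alpha$ is less than $\omega^\alpha$. Define the \emph{weight} of a monomial and the \emph{complexity} of an expression by
\[
\wt([y_1]\cdots[y_l]g)=\omega^{c(y_1)}\oplus\cdots\oplus\omega^{c(y_l)},\qquad c(x)=\bigoplus_{\mu}\omega^{\wt(\mu)},
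\]
where $\mu$ runs over the monomials of $x$. Then $c(gxh)=c(x)$ for $g,h\in G$, and
\[
c(x+x')\leqslant c(x)\oplus c(x'),\qquad \wt(\mu\mu')=\wt(\mu)\oplus\wt(\mu').
\]
All these ordinals are less than $\varepsilon_0$, so $c(y)<c(x)$ whenever $[y]$ is an atom of $x$.

\begin{defn}
Let $\A$ be a $k[H]$-ring. Recursively, $x\in\X_H$ is \emph{defined} in $\A$ if, for each atom $[y]$ of $x$, the expression $y$ is defined in $\A$ and its value is a unit. The \emph{value} of $x$ is obtained by substituting the inverses of these units for the atoms. We call $x$ \emph{faithful} in $\A$ if it is defined in $\A$ and its value is zero when $\bar x=0$ and a unit when $\bar x\neq0$.
\end{defn}

An expression with trivial source has the scalar value $\bar x$ and is always faithful. If all of $\X_H$ is faithful in $\A$, then $k[H]\to\A$ extends to a homomorphism $\D_H\to\A$. The following is the usual linearisation of rational expressions \cite[Chapter 7]{Coh}.

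\begin{lem}\label{lem:linear}
For $x\in\X_H$ there are an integer $n$ and an $(n+1)\times(n+1)$ matrix $B$ over $k[H]$ such that, over every $k[H]$-ring in which $x$ is defined, $B$ is equivalent to the diagonal matrix with entries $1,\dots,1$ and the value of $x$.
\end{lem}
\begin{proof}
We construct $B=\left(\begin{smallmatrix}C&u\\v&w\end{smallmatrix}\right)$ so that $C$ is invertible and the value of $x$ is $w-vC\inv u$ whenever $x$ is defined. For $x\in k[H]$ take $n=0$. For sums and products, respectively, use
\[
\begin{pmatrix}C&0&u\\0&C'&u'\\v&v'&w+w'\end{pmatrix},\qquad
\begin{pmatrix}C&uv'&uw'\\0&C'&u'\\v&wv'&ww'\end{pmatrix}.
\]
Finally, if $w-vC\inv u$ is a unit, then $B$ is invertible and the inverse of this unit is the last entry of $B\inv$, which has the required form.
\end{proof}

\begin{lem}\label{lem:expansion}
Let $H=K\rtimes\langle t\rangle\leqslant G$, and let $x\in\X_H$ be normalised with $S(x)\not\leqslant K$. There are expressions $x_j\in\X_K$, for $j\in\Z$, which are zero for $j\ll0$ and satisfy the following.
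\begin{enumerate}
\item $c(x_j)<c(x)$ for all $j$.
\item Let $\A$ be a $k[K]$-ring with an automorphism extending conjugation by $t$. Suppose that all expressions in $\X_K$ of complexity less than $c(x)$ are faithful in $\A$. Then $x$ is defined in $\A((t))$, and has the same value as $\sum_j x_jt^j$.
\end{enumerate}
In particular, $\bar x=\sum_j\bar x_jt^j$ in $\D_K((t))$.
\end{lem}
\begin{proof}
The last assertion is the case $\A=\D_K$. We induct on $c(x)$, and first attach to each atom $[y]$ of $x$ a series in $\X_K((t))$ whose value in $\A((t))$ is inverse to that of $y$. If $y\in\X_K$, we take $[y]$ itself. Otherwise, induction provides a series $\sum y_jt^j$ for $y$. Let $m$ be least with $\bar y_m\neq0$, and write $y_m=zg$ with $z$ normalised and $g\in K$. Put $u=t^{-m}g\inv[z]$ and take the series
\[
\sum_{l\geqslant0}\Bigl(-u\sum_{j>m}y_jt^j\Bigr)^l u .
\]
This has the required value, because in $\A$ the $y_j$ with $j<m$ vanish and $z$ is a unit. Every atom $[y']$ of its coefficients satisfies $c(y')<c(y)$, so every monomial of its coefficients has weight less than $\omega^{c(y)}$.

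Substituting these series for the atoms turns each monomial $\mu$ of $x$ into a series $\sum\mu_jt^j$, and turns $x$ into a series $\sum x_jt^j$ satisfying (2). If all atoms of $\mu$ lie in $\X_K$, then only one $\mu_j$ is non-zero, and it is a monomial of weight $\wt(\mu)$. Otherwise, all monomials of all the $\mu_j$ have weight less than $\wt(\mu)$, so $c(\mu_j)<\omega^{\wt(\mu)}$ for every $j$. Hence
\[
c(x_j)\leqslant\bigoplus_\mu c(\mu_j)\leqslant c(x),
\]
and the second inequality is strict if $x$ has a monomial of the second kind. If it has none, then one monomial lies in degree zero, because $x$ is normalised, and another does not, because $S(x)\not\leqslant K$. So for each $j$ some $\mu_j$ is zero, and the inequality is again strict.
\end{proof}

\section{Proof of the main result}

Let $N\trianglelefteq\Gamma$, and suppose that $N$ and $Q=\Gamma/N$ have Conradian orders. Give $\Gamma$ the lexicographic order. For $q\in Q$, let $R_q\subseteq k[\Gamma]$ be the span of the coset $q$. Let $W\subseteq k((\Gamma))$ consist of the series $\sum_q w_q$ with $w_q\in R_q$ and $\{q:w_q\neq0\}$ well-ordered.

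A $Q\times Q$ matrix $x=(x_{pq})$ with $x_{pq}\in R_{pq\inv}$ is \emph{tame} if, for every well-ordered $S\subseteq Q$,
\begin{itemize}[nosep]
\item each row has finitely many non-zero entries in the columns indexed by $S$, and
\item the set of rows having a non-zero entry in those columns is well-ordered.
\end{itemize}
The tame matrices form a ring containing $k[\Gamma]$, which acts on $W$ by right $k[N]$-linear maps. A tame matrix $x$ is \emph{monic} if there is an order-preserving bijection $\nu\colon Q\to Q$ such that $x_{\nu(q)q}\in k^\times\Gamma$ and $x_{pq}=0$ for $p<\nu(q)$. The next lemma is a form of Dubrovin's extension of Neumann's lemma \cite{Dub}.

\begin{lem}\label{lem:monic}
A monic matrix has a tame inverse.
\end{lem}
\begin{proof}
The entries $x_{\nu(q)q}$ form a tame matrix $u$ with tame inverse, and $u\inv x=1-y$, where $y$ is tame and $y_{pq}=0$ unless $p>q$. We show that $\sum_{l\geqslant0}y^l$ is a well-defined tame matrix.

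Fix a well-ordered $S\subseteq Q$. A \emph{path} is a sequence $q_0,\dots,q_l$ with $q_0\in S$ and $y_{q_{j+1}q_j}\neq0$ for all $j$; its \emph{end} is $q_l$. An infinite sequence of distinct paths with non-increasing ends is \emph{bad}. It suffices to show that there is no bad sequence, since then the ends form a well-ordered set and each is the end of finitely many paths.

If there is a bad sequence, choose one, $\pi_1,\pi_2,\dots$, in which each $\pi_i$ is as short as possible given its predecessors. Almost all $\pi_i$ have positive length; for these, let $\pi_i'$ be $\pi_i$ with its end removed. If a subsequence $\pi'_{i_1},\pi'_{i_2},\dots$ were bad, then so would be $\pi_1,\dots,\pi_{i_1-1},\pi'_{i_1},\pi'_{i_2},\dots$, contrary to minimality. So the ends of the $\pi_i'$ form a well-ordered set, and each is the end of finitely many distinct $\pi'_i$. As $y$ is tame, the ends of the $\pi_i$ also form a well-ordered set, and each is the end of finitely many $\pi_i$. This is impossible for a bad sequence.
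\end{proof}

The next two propositions concern a countable locally indicable group $G$ for which $\D_{k[G]}$ exists, together with the following data.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Epimorphisms $\Gamma_0\to\Gamma_1\to\cdots$ of locally indicable groups with direct limit $G$, such that every $\D_{k[\Gamma_i]}$ exists and $k[G]\to\germ k[\Gamma_i]$ extends to a homomorphism $\D_G\to\germ\D_{\Gamma_i}$.
\item Locally indicable quotients $Q_i$ of $G$ such that each non-trivial element of $G$ survives in almost all $Q_i$.
\end{enumerate}
Put $N_i=\ker(\Gamma_i\to Q_i)$. We will take $\Gamma_i=G$ for Theorem~\ref{thm:intro_main} and $Q_i=G$ for Theorem~\ref{thm:intro_coherence}. If $H\leqslant G$ has preimage $H_i$ in $\Gamma_i$, then $\D_H$ maps into $\germ\D_{H_i}$, because this subring is division closed.

\begin{prop}\label{prop:tame}
Choose Conradian orders on all $N_i$ and $Q_i$, and let $W_i\subseteq k((\Gamma_i))$ be as above. If $x\in\D_G$ is non-zero, then $x^{(i)}$ acts on $W_i$ as a monic matrix for almost all $i$.
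\end{prop}
\begin{proof}
We induct on the complexity of an expression for $x$, which we may assume is normalised. By induction and Lemma~\ref{lem:monic}, its atoms act on $W_i$ as tame matrices for almost all $i$, and hence so does $x$. It remains to find the lowest entry of each column.

Let $H$ be the source of the expression. We may assume that $H\neq1$. Let $H/K\cong\Z^r$ be the largest torsion-free Abelian quotient of $H$, and write $bx=a$ with $a,b\in\D_K*\Z^r$ non-zero. For a non-zero homomorphism $\chi\colon H\to\R$, let $a_\chi$ and $b_\chi$ be the sums of the terms of $a$ and $b$ on which $\chi$ is least, and put $x_\chi=b_\chi\inv a_\chi$. There are only finitely many pairs $(a_\chi,b_\chi)$. The characters giving a fixed pair are cut out by rational linear equations and strict inequalities, so every pair arises from an epimorphism $\varphi\colon H\to\Z$. Now $x_\varphi$ is the lowest term of $x$ in $\D_{\ker\varphi}((t))$, so it has an expression of smaller complexity by Lemma~\ref{lem:expansion}.

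Consequently, for almost all $i$ the following hold: every $x_\chi^{(i)}$ acts as a monic matrix; the elements $x^{(i)}$ and $x_\chi^{(i)}$ lie in $\D_{H_i}$; each term of $a$ and $b$ lifts to a non-zero element of $\D_{K_i}*\Z^r$ of the same degree; the identities $bx=a$ and $b_\chi x_\chi=a_\chi$ lift; and the image $\bar H$ of $H$ in $Q=Q_i$ is non-trivial. Fix such an $i$ and omit the superscripts.

For $q\in Q$, let $C$ be the smallest convex subgroup containing $q\inv\bar Hq$, let $\theta\colon C\to\R$ be the associated homomorphism, and call $\beta=qC$ the \emph{block} of $q$. If $c\in C$, then $\theta$ is non-zero on $(qc)\inv\bar Hqc$, so $qc$ has the same block as $q$. The blocks therefore partition $Q$ into convex $\bar H$-invariant sets. Define a height function on $\beta$ and a non-zero character of $H$ by
\[
h(qc)=\theta(c),\qquad \chi(g)=\theta(q\inv\bar gq).
\]
Then $h$ is order-preserving, and $h(\bar gp)=\chi(g)+h(p)$ for $g\in H$ and $p\in\beta$.

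Truncation of series in $k((\Gamma_i))$ to the preimage of $\beta$ commutes with $k[H_i]$, and therefore with $\D_{H_i}$. In the same way, truncation to a level set of $h$ commutes with $\D_{K_i}$. A non-zero series $w$ supported over $\beta$ has a component of least height, which we denote by $\low(w)$. Since $a_\chi$ acts injectively, $\low(aw)=a_\chi\low(w)$, and similarly for $b$. Applying this to $bxw=aw$ gives
\[
\low(xw)=x_\chi\low(w).
\]
Take $w$ to be a group element lying over $p\in\beta$. We find that the $p$th columns of $x$ and $x_\chi$ have the same lowest non-zero entry, in the same position. The bijection $\nu$ belonging to the monic matrix $x_\chi$ preserves $\beta$ and its complement, so it restricts to an order-preserving bijection of $\beta$. Since the blocks are convex, these restrictions combine to an order-preserving bijection of $Q$. Thus $x$ is monic.
\end{proof}

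\begin{prop}\label{prop:split}
Let $A$ be a $b\times a$ matrix over $k[G]$ of rank $a$ over $\D_G$. For almost all $i$, the map $A^{(i)}\colon k[\Gamma_i]^a\to k[\Gamma_i]^b$ is a split injection of right $k[N_i]$-modules.
\end{prop}
\begin{proof}
Apply Proposition~\ref{prop:tame} to the entries of a left inverse of $A$ over $\D_G$, once for a choice of orders on the $Q_i$ and once for the reverse orders. For almost all $i$, and with $Q=Q_i$, we obtain $k[N_i]$-linear maps
\[
B^+,B^-\colon k[\Gamma_i]^b\to\prod_{q\in Q}R_q^a
\]
such that both $B^\pm A^{(i)}$ are the inclusion. Enumerate $Q$ as $q_1,q_2,\dots$, and let $S_n^\pm\subseteq Q$ be the union of the supports of the elements of $B^\pm(R_{q_n}^b)$. Each $S_n^+$ is well-ordered, and each $S_m^-$ is well-ordered in the reverse order. Hence $S_n^+\cap S_m^-$ is finite for all $m$ and $n$. Put
\[
Q^-=\bigcup_{n}\bigl(S_n^+\smallsetminus(S_1^-\cup\dots\cup S_n^-)\bigr),\qquad Q^+=Q\smallsetminus Q^-.
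\]
Then $S_n^+\cap Q^+$ and $S_n^-\cap Q^-$ are finite for every $n$. The map that agrees with $B^+$ in the coordinates $Q^+$ and with $B^-$ in the coordinates $Q^-$ therefore takes values in $\bigoplus_qR_q^a=k[\Gamma_i]^a$. It is a $k[N_i]$-linear left inverse of $A^{(i)}$.
\end{proof}

Theorem~\ref{thm:intro_main} is the case $k=\Q$ of the next result, since residually locally indicable groups are locally indicable.

\begin{thm}\label{thm:main}
Let $G$ be a locally indicable group such that $\D_{k[G]}$ exists. Suppose that $\cd_k(G)=n\geqslant1$ and that $G$ is of type $\FP_{n-1}(k)$.
\begin{enumerate}
\item If $b_n^{\D_{k[G]}}(G)=0$, then there is a finite set $F\subseteq G\smallsetminus\{1\}$ such that $\cd_k(N)<n$ whenever $N\trianglelefteq G$ is disjoint from $F$ and $G/N$ is locally indicable.
\item If $\cd_k(N)<n$ for some $N\trianglelefteq G$ with $G/N$ amenable, then $b_n^{\D_{k[G]}}(G)=0$.
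\end{enumerate}
\end{thm}
\begin{proof}
(1) Take a resolution $0\to P_n\to\dots\to P_0\to k$ by projective right modules in which $P_0,\dots,P_{n-1}$ are finitely generated and $P_{n-1}=k[G]^b$. By hypothesis, $P_n\otimes\D_G\to\D_G^b$ is injective, so $P_n$ is finitely generated by Lemma~\ref{lem:fg}. In particular, $G$ is finitely generated. Write $P_n=e\,k[G]^a$ with $e$ idempotent, and represent $P_n\to P_{n-1}$ by a matrix $A$ with $Ae=A$. Then $A'=\left(\begin{smallmatrix}A\\1-e\end{smallmatrix}\right)$ has rank $a$ over $\D_G$.

If there were no set $F$, we could find normal subgroups $N_i$ with $\cd_k(N_i)=n$ such that the quotients $Q_i=G/N_i$ satisfy (b). By Proposition~\ref{prop:split} with $\Gamma_i=G$, the map $A'$ has a $k[N_i]$-linear left inverse $r$ for some $i$. Then $v\mapsto e\,r(v,0)$ splits $P_n\to P_{n-1}$ over $k[N_i]$. So $\cd_k(N_i)<n$, a contradiction.

(2) The crossed product $T=\D_N*G/N$ is the $k[G]$-module induced from $\D_N$, so $\h_n(G;T)=\h_n(N;\D_N)=0$. The Ore localisation $\D_G$ of $T$ is flat over $T$, so $\h_n(G;\D_G)=0$.
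\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:free_by_C}]
A torsion-free group with $\cd_\Q\leqslant1$ is free, by Dunwoody's theorem \cite{Dun}. We may therefore assume that $\cd_\Q(G)=2$. Let $F$ be given by Theorem~\ref{thm:main}. Since $\mathcal C$ is closed under finite products, some homomorphism from $G$ to a group in $\mathcal C$ has kernel $N$ disjoint from $F$. Then $\cd_\Q(N)\leqslant1$, so $N$ is free.
\end{proof}

\section{Matrices over two-dimensional groups}

From now on $k=\Q$, and $\mathcal L$ denotes the class of locally indicable groups $G$ with $\cd_\Q(G)\leqslant2$ and $\bt{2}(G)=0$. The goal of this section is to lift $\D_G$ along an arbitrary sequence of groups with direct limit $G\in\mathcal L$.

For a right $\Q[G]$-module $M$, put $d(M)=\dim_{\D_G}(M\otimes\D_G)$. Part (1) of the next lemma was proved for fundamental groups of finite reducible complexes without proper powers in \cite[Theorem 1.7]{JL}, and (2) follows from it as in that paper.

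\begin{lem}\label{lem:weak}
Let $G\in\mathcal L$ and $R=\Q[G]$, and let $J\leqslant R^b$ be finitely generated.
\begin{enumerate}
\item $\Tor_2^R(M,\D_G)=0$ for every right module $M$, and similarly for left modules. Every subgroup of $G$ lies in $\mathcal L$.
\item There is an exact sequence $0\to P_1\to P_0\to J\to0$ with $P_0$ and $P_1$ finitely generated projective.
\item The inclusion $J\to R^b$ factors through a finitely generated projective module $P$ with $d(P)\leqslant d(J)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $\Tor_2^R(M,\D_G)=\h_2(G;M\otimes_\Q\D_G)$, where $g(m\otimes x)=mg\inv\otimes gx$. Fix a Conradian order. By Theorem~\ref{thm:grater}, $\D_G$ embeds in $\Q((G))$ as a left module. The map
\[
m\otimes\sum\lambda_gg\mapsto\sum(\lambda_g\,mg)\,g
\]
embeds $M\otimes_\Q\Q((G))$ equivariantly in the space of series with well-ordered support and coefficients in $M$, on which $G$ acts only by translation. A $\Q$-basis of $M$ embeds this space in a product of copies of $\Q((G))$. That product is a $\D_G$-module, hence a direct sum of copies of $\D_G$, so its second homology vanishes. Since $\cd_\Q(G)\leqslant2$, the functor $\h_2(G;-)$ preserves injections on $R$-modules. Thus $\Tor_2^R(M,\D_G)=0$.

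The statement for left modules follows by applying the involution of $\U(G)$. Taking $M=\Q\otimes_{\Q[H]}R$ gives $\h_2(H;\D_G)=0$ for $H\leqslant G$, so $H\in\mathcal L$.

(2) The ring $R$ has global dimension at most two. Hence, if $P_0\to J$ is a surjection from a finitely generated free module, then its kernel $P_1$ is projective. By (1) applied to $R^b/J$, the map $P_1\otimes\D_G\to P_0\otimes\D_G$ is injective. Now use Lemma~\ref{lem:fg}.

(3) Write $(-)^*=\Hom_R(-,R)$. There is an exact sequence
\[
0\to J^*\to P_0^*\to P_1^*\to E\to0,
\]
so $J^*$ is projective. By (1) applied to $E$, the space $\D_G\otimes J^*$ embeds in the kernel of $\D_G\otimes P_0^*\to\D_G\otimes P_1^*$. This kernel is $\Hom_R(J,\D_G)$, which has dimension $d(J)$. So $J^*$ is finitely generated, and we may take $P=J^{**}$.
\end{proof}

For $H\in\mathcal L$ and a matrix $B$ over $\Q[H]$, let $\rho_H(B)$ be the least value of $d(P)$, where $P$ is a finitely generated projective module through which $B$ factors. This is a projective analogue of the inner rank used in \cite{DS}. Clearly $\rho_H(B)\geqslant\rk_H(B)$. Inducing a factorisation shows that $\rho_H(B)\leqslant\rho_K(B)$ if $B$ has entries in $\Q[K]$ for a subgroup $K\leqslant H$.

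\begin{lem}
The function $\rho_H$ is a Sylvester rank function.
\end{lem}
\begin{proof}
Only the inequality for a block triangular matrix $\left(\begin{smallmatrix}B&X\\0&C\end{smallmatrix}\right)$ needs proof. Let $P$ realise its $\rho_H$-rank, and let $J$ be the image of $P$ in the target. Projecting onto the second block gives an exact sequence $0\to J'\to J\to J''\to0$, where $J'$ and $J''$ are submodules of free modules containing the images of $B$ and $C$, respectively. By Lemma~\ref{lem:weak}, $J''$ is finitely presented and $\Tor_1(J'',\D_H)=0$. Hence $J'$ is finitely generated, and Lemma~\ref{lem:weak}(3) gives
\[
\rho_H(B)+\rho_H(C)\leqslant d(J')+d(J'')=d(J)\leqslant d(P).\qedhere
\]
\end{proof}

Let $\E_H$ be the division $\Q[H]$-ring whose rank function is $\rho_H$. If $H=K\rtimes\langle t\rangle$, then conjugation by $t$ preserves $\rho_K$, and so extends to $\E_K$. The next comparison is of the kind used in \cite{Jai}.

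\begin{lem}\label{lem:toeplitz}
Let $H=K\rtimes\langle t\rangle\in\mathcal L$. If a matrix $B$ over $\Q[H]$ has rank $r$ over $\E_K((t))$, then $\rho_H(B)\leqslant r$.
\end{lem}
\begin{proof}
After multiplying by a power of $t$, write $B=B_0+\dots+B_s$ with $B_j$ supported on $t^jK$. Let $T_m$ be the block matrix over $\Q[K]$ whose $(l+j,l)$ block is $t^{-l-j}B_jt^l$ for $0\leqslant l<m$ and $0\leqslant j\leqslant s$, and whose other blocks are zero.

Over $\E_K$, it represents multiplication by $B$ on vectors of polynomials in $t$ of degree less than $m$. Its image consists of vectors of polynomials of degree less than $m+s$, all lying in an $r$-dimensional right $\E_K((t))$-space. Vectors with the same lowest degree and $\E_K$-independent lowest coefficients are independent over $\E_K((t))$. Filtering by lowest degree therefore gives $\rho_K(T_m)\leqslant(m+s)r$.

Over $\Q[H]$, the matrix $T_m$ is equivalent to the one with blocks $B_j$ in the same positions. This represents multiplication by $\sum B_jz^j$ on vectors of polynomials of degree less than $m$ in a central variable $z$. In the basis of powers of $z-1$, its first $m$ block rows form a block triangular matrix with diagonal blocks $B$. Hence
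\[
m\rho_H(B)\leqslant\rho_H(T_m)\leqslant\rho_K(T_m)\leqslant(m+s)r,
\]
and we let $m\to\infty$.
\end{proof}

For free-by-cyclic groups, the following theorem is contained in \cite{HL}.

\begin{thm}\label{thm:factor}
Let $G\in\mathcal L$. A matrix over $\Q[G]$ of rank $r$ over $\D_G$ factors through a finitely generated projective module $P$ with $d(P)=r$.
\end{thm}
\begin{proof}
We show by induction on $c(x)$, for all subgroups $H\leqslant G$ at once, that every $x\in\X_H$ is faithful in $\E_H$. This gives a homomorphism of $\Q[G]$-rings $\D_G\to\E_G$, and hence $\rho_G=\rk_G$.

We may assume that $x$ is normalised and that $S=S(x)$ is non-trivial. By induction, $x$ is defined in $\E_H$. Let $B$ be the $(n+1)\times(n+1)$ matrix over $\Q[S]$ given by Lemma~\ref{lem:linear}. If $\bar x\neq0$, then $\rho_H(B)\geqslant\rk_H(B)=n+1$, so the value of $x$ in $\E_H$ is non-zero.

Suppose that $\bar x=0$, and write $S=K\rtimes\langle t\rangle$. The expressions $x_j$ of Lemma~\ref{lem:expansion} all satisfy $\bar x_j=0$. By induction they vanish in $\E_K$, and that lemma shows that $x$ has value zero in $\E_K((t))$. So $B$ has rank $n$ over $\E_K((t))$. By Lemma~\ref{lem:toeplitz}, $\rho_H(B)\leqslant\rho_S(B)\leqslant n$, and thus $x$ has value zero in $\E_H$.
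\end{proof}

We need one analytic fact, which is essentially due to Linnell \cite{Lnl}.

\begin{lem}\label{lem:linnell}
Let $\Lambda=K\rtimes\langle t\rangle$ be any group of this form, and let $b_1,\dots,b_s$ be $n\times n$ matrices over $\U(K)$. Then $b=1+\sum_{j=1}^sb_jt^j$ is invertible over $\U(\Lambda)$.
\end{lem}
\begin{proof}
After clearing denominators on the left, we may assume that $b=\sum_{j=0}^sb_jt^j$, where the $b_j$ are matrices over $\mathcal N(K)$ and $b_0$ is injective. We must show that the kernel $V$ of $b$ on $\ell^2(\Lambda)^n$ is zero. Let $p_V$ be the orthogonal projection onto $V$, and let $\pi_m$ be the orthogonal projection onto the functions supported on $tK\cup\dots\cup t^mK$. The component of $\xi\in V$ on a coset $t^lK$ is determined by the preceding $s$ components. So $\pi_m\xi$ is determined by $\pi_s\xi$, and
\[
m\dim_\Lambda V=\tr_K(\pi_mp_V\pi_m)\leqslant\dim_K\overline{\pi_mV}\leqslant sn
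\]
for all $m$. Hence $V=0$.
\end{proof}

L\"uck approximation in the space of marked groups \cite[Theorem 1.5]{JLA} says that von Neumann ranks converge along a sequence of groups tending to a locally indicable group. In the following situation, the ranks are eventually constant.

\begin{prop}\label{prop:lift}
Let $G\in\mathcal L$ be the direct limit of a sequence of epimorphisms $\Gamma_0\to\Gamma_1\to\cdots$ of arbitrary groups. Then $\Q[G]\to\germ\Q[\Gamma_i]$ extends to a homomorphism $\D_G\to\germ\U(\Gamma_i)$.
\end{prop}
\begin{proof}
For $H\leqslant G$ with preimages $H_i\leqslant\Gamma_i$, put $\U_H=\germ\U(H_i)$. We show by induction on $c(x)$, for all $H$ at once, that every $x\in\X_H$ is faithful in $\U_H$. As before, we may assume that $x$ is normalised and that $S=S(x)$ is non-trivial, and $x$ is defined in $\U_H$ by induction. Let $(x^{(i)})$ represent its value, and let $B$ be the matrix over $\Q[S]$ given by Lemma~\ref{lem:linear}. For almost all $i$,
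\[
\rk_{H_i}(B^{(i)})=n+\rk_{H_i}(x^{(i)}).
\]

If $\bar x=0$, then Theorem~\ref{thm:factor} gives a factorisation $B=B_1eB_2$ over $\Q[H]$, where $e$ is an idempotent matrix of trace $n$. For almost all $i$, this factorisation lifts to $\Q[H_i]$ and $e^{(i)}$ is an idempotent of trace $n$. Thus $\rk_{H_i}(B^{(i)})\leqslant n$, and so $x^{(i)}=0$.

Suppose that $\bar x\neq0$, and write $S=K\rtimes\langle t\rangle$. Conjugation by the lifts of $t$ defines an automorphism of $\U_K$. By induction and Lemma~\ref{lem:expansion}, the value of $x$ in $\U_K((t))$ is a non-zero series whose lowest coefficient is a unit. Hence $B$ is invertible over $\U_K((t))$. Truncating its inverse gives a matrix $B'$ of Laurent polynomials over $\U_K$ such that $B'B=1+\sum_{j=1}^sb_jt^j$ for some matrices $b_j$ over $\U_K$. This amounts to finitely many identities in $\U_K$, so it holds over $\U(S_i)$ for almost all $i$. By Lemma~\ref{lem:linnell}, $B^{(i)}$ then has full rank, and $x^{(i)}$ is a unit.
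\end{proof}

\section{Coherence}

For a group $\Gamma$, let $\Rad(\Gamma)$ be the union of its finitely generated subgroups with finite Abelianisation. This union is directed, so it is a normal subgroup, and every homomorphism to a locally indicable group kills it.

The quotient $\Gamma/\Rad(\Gamma)$ is locally indicable. Indeed, suppose that $L=\langle g_1,\dots,g_l\rangle\leqslant\Gamma$ has image with finite Abelianisation. Then $g_j^m\in[L,L]n_j$ for some $m\geqslant1$ and $n_j\in\Rad(\Gamma)$. The $n_j$ lie in a finitely generated subgroup $L'$ with finite Abelianisation. So $\langle L,L'\rangle$ has finite Abelianisation, and $L\leqslant\Rad(\Gamma)$.

We will use the theorem of Howie and Schneebeli \cite{HS}: if $N$ is locally indicable and $f$ is a map of projective $\Q[N]$-modules such that $f\otimes_{\Q[N]}\Q$ is injective, then $f$ is injective.

\begin{thm}\label{thm:li_fp}
If $G\in\mathcal L$ is finitely generated, then $G\cong\Gamma/\Rad(\Gamma)$ for some finitely presented group $\Gamma$.
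\end{thm}
\begin{proof}
Write $G=F/R$ with $F$ free of finite rank $b$. The relation module $\h_1(R;\Q)$ is the kernel of the map from $\Q[G]^b$ onto the augmentation ideal $I_G$. By Lemma~\ref{lem:weak}(2) and Schanuel's lemma, it is finitely generated and projective. Enumerate $R$ as $r_1,r_2,\dots$ so that $r_1,\dots,r_a$ generate this module. Put
\[
\Lambda_i=F/\langle\!\langle r_1,\dots,r_{a+i}\rangle\!\rangle,\qquad\Gamma_i=\Lambda_i/\Rad(\Lambda_i),\qquad N_i=\ker(\Gamma_i\to G).
\]
Then $\h_1(N_i;\Q)=0$ for all $i$. It suffices to show that some $N_i$ is trivial.

The groups $\Gamma_i$ are locally indicable and have direct limit $G$. The homomorphism of Proposition~\ref{prop:lift} takes values in the division closed subring $\germ\D_{\Gamma_i}$. So conditions (a) and (b) of Section~4 hold with $Q_i=G$.

Let $A$ be the $b\times a$ matrix of Fox derivatives of $r_1,\dots,r_a$. Over $\Q[G]$ its image is the relation module, so there is an idempotent matrix $e$ such that $Ae=A$ and $A$ is injective on $e\,\Q[G]^a$. Since $\bt{2}(G)=0$, the matrix $\left(\begin{smallmatrix}A\\1-e\end{smallmatrix}\right)$ has rank $a$ over $\D_G$. Choose $i$ such that $e^2=e$ and $Ae=A$ hold over $\Q[\Gamma_i]$ and Proposition~\ref{prop:split} applies to this matrix. As in the proof of Theorem~\ref{thm:main}, the map $A\colon e\,\Q[\Gamma_i]^a\to\Q[\Gamma_i]^b$ splits over $\Q[N_i]$. Hence $U=\Q[\Gamma_i]^b/A\,\Q[\Gamma_i]^a$ is a projective $\Q[N_i]$-module.

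The relations $r_1,\dots,r_a$ hold in $\Gamma_i$, so there is a natural map $U\to\Q[\Gamma_i]$ with image $I_{\Gamma_i}$. Applying $-\otimes_{\Q[N_i]}\Q$ turns it into the inclusion $I_G\to\Q[G]$. By the theorem of Howie and Schneebeli, the map is injective. Therefore
\[
0\to U\to\Q[\Gamma_i]\to\Q\to0
\]
is a projective resolution over $\Q[N_i]$. By \cite{Dun}, the torsion-free group $N_i$ is free, and since $\h_1(N_i;\Q)=0$ it is trivial.
\end{proof}

To dispose of the radical we use Howie's tower method \cite{How}. This is the only step that requires a $2$-complex.

\begin{lem}\label{lem:tower}
Let $Y$ be a connected simplicial complex of dimension at most two, and let $\psi\colon\pi_1(Y)\to\Gamma$ be a homomorphism such that $\h_2(Y;\U(\Gamma))=0$. Then $\psi$ kills $\Rad(\pi_1(Y))$.
\end{lem}
\begin{proof}
Write $\U=\U(\Gamma)$; all coefficient systems are pulled back from $Y$. Let $L\leqslant\pi_1(Y)$ be finitely generated with finite Abelianisation. Then $L$ is a quotient of a finitely presented group with finite Abelianisation. So there are a finite connected simplicial $2$-complex $D$ with $b_1(D)=0$ and a simplicial map $D\to Y$ such that $\pi_1(D)$ maps onto $L$.

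Consider the factorisations $D\to Z\to Y$ into simplicial maps such that $D\to Z$ is surjective and $\h_2(Z;\U)=0$. The image of $D$ in $Y$ gives one. Choose one for which $Z$ has as many vertices as possible.

Suppose that $b_1(Z)>0$, and let $\widehat Z\to Z$ be a connected infinite cyclic cover. A $2$-cycle of $\widehat Z$ with coefficients in $\U$ is a $2$-cycle of $Z$ with coefficients in $\U[z^{\pm1}]$. If it were non-zero, then dividing it by the largest possible power of $z-1$ and setting $z=1$ would give a non-zero element of $\h_2(Z;\U)$. So $\h_2(\widehat Z;\U)=0$. Since $b_1(D)=0$, the map $D\to Z$ lifts to $\widehat Z$, and the image $Z'$ of the lift gives another factorisation. By maximality, the surjection $Z'\to Z$ is bijective on vertices, and hence is an isomorphism. Thus the cover has a section, which is impossible.

So $b_1(Z)=0$. Let $\Lambda$ be the image of $\pi_1(Z)$ in $\Gamma$. Computing the Euler characteristic with coefficients in $\Q$ and in $\U$ gives
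\[
1\leqslant\chi(Z)=\dim_\U\h_0(Z;\U)-\dim_\U\h_1(Z;\U)\leqslant 1/|\Lambda|.
\]
Hence $\Lambda$ is trivial, and so is $\psi(L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro_coherence}]
Let $X$ be an aspherical simplicial complex of dimension at most two with fundamental group $G$. The module $\h_2(X;\U(G))$ has dimension zero and lies in a free $\U(G)$-module, so it vanishes. By Lemma~\ref{lem:tower}, $\Rad(G)=1$. Thus $G$ is locally indicable, and $G\in\mathcal L$.

Subgroups of $G$ also lie in $\mathcal L$ and have geometric dimension at most two. It therefore suffices to assume that $G$ is finitely generated and to prove that it is finitely presented.

By Theorem~\ref{thm:li_fp}, $G=\Gamma/\Rad(\Gamma)$ with $\Gamma$ finitely presented. The quotient map $\Gamma\to G$ factors through $\Gamma_0=\pi_1(Y)$ for some finite connected subcomplex $Y\subseteq X$. Adding the relations of $G$ to $\Gamma_0$ one at a time, we obtain epimorphisms $\Gamma_0\to\Gamma_1\to\cdots$ of finitely presented groups with direct limit $G$.

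Since $\h_2(Y;\D_G)\subseteq\h_2(X;\D_G)=0$, the second boundary matrix of $Y$ has a left inverse over $\D_G$. By Proposition~\ref{prop:lift}, it has a left inverse over $\U(\Gamma_i)$ for some $i$, so $\h_2(Y;\U(\Gamma_i))=0$. By Lemma~\ref{lem:tower}, the map $\Gamma_0\to\Gamma_i$ kills $\Rad(\Gamma_0)$. Hence $\Gamma\to\Gamma_i$ kills $\Rad(\Gamma)$ and induces a section of $\Gamma_i\to G$. As a retract of a finitely presented group, $G$ is finitely presented.
\end{proof}

\end{document}
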